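\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\A}{\mathbb A}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fo}{\mathfrak o}
\newcommand{\fS}{\mathfrak S}
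\newcommand{\e}{\mathbf e}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\GSp}{\mathrm{GSp}}
\newcommand{\Frob}{\mathrm{Frob}}
\newcommand{\Reg}{\mathrm{Reg}}
\newcommand{\opt}{\mathrm{opt}}
\newcommand{\Nm}{\mathrm N}
\newcommand{\bs}{\backslash}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\renewcommand{\thepart}{\Roman{part}}

\title[Derived Hecke operators on Siegel threefolds]
{Venkatesh's conjecture for derived Hecke operators on Siegel threefolds: lifts from real quadratic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Hecke eigenvalues of a paramodular newform of weight two occur in degrees $0$ and $1$ of the coherent cohomology of the Siegel threefold. Venkatesh's conjecture predicts that a motivic class controls the derived Hecke operators between these degrees. We treat all paramodular newforms of weight two lifted from non-Galois-invariant Hilbert newforms over real quadratic fields, which include those attached to Weil restrictions of elliptic curves. We prove that, up to a constant independent of $p$, the derived Hecke operator at $p$ is given by Ramakrishnan's higher Chow cycle on the Hilbert modular surface, reduced modulo $p$ and evaluated on supersingular curves. The main tool is an integral Fourier--Jacobi period on coherent $H^1$.
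\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

This article concerns Venkatesh's conjecture on derived Hecke operators \cite{Ven} for Siegel modular forms of weight two. When a system of Hecke eigenvalues occurs in several cohomological degrees, the conjecture describes the operators between these degrees in terms of the motivic cohomology of the adjoint motive. Harris--Venkatesh \cite{HV} formulated it for the coherent cohomology of modular curves. See \cite{Hor,Ata} for Hilbert and unitary Shimura varieties, and \cite{PV,Oh,HP} for the archimedean counterpart.

Let $f$ be a cuspidal paramodular newform of weight two and of general type, and let $\cO$ be the ring of integers of its Hecke field. Let $N$ be a multiple of $6$ and of the level of $f$. Let $Y$ be a smooth toroidal compactification over $\Z[1/N]$ of the Siegel threefold of full level $N$, and let $\omega$ be the determinant of the Hodge bundle. Put
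\[
 \cL:=\omega^2(-\partial Y),\qquad M^i(R):=H^i(Y_R,\cL).
\]
In characteristic zero, the paramodular newvectors with the eigenvalues of $f$ form a line in $M^0$ and a line in $M^1$. We scale $f$ to lie in $M^0(\cO[1/N])$ and choose $f^\vee\in M^1(\cO[1/N])$ spanning the second line.

Let $p$ and $\ell$ be primes not dividing $N$, with $\ell^n\Vert p-1$, and fix a surjection $\log_\ell:\F_p^\times\to\Z/\ell^n$. The character $\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\mapsto\log_\ell\det d$ of the Siegel congruence subgroup $\Gamma_0(p)$ gives a class in $H^1$ of the structure sheaf modulo $\ell^n$. Inserting the cup product with this class into the Hecke correspondence of $\mathrm{diag}(1,1,p,p)$ gives the \emph{derived Hecke operator}
\[
 T_p:M^0(\cO/\ell^n)\longrightarrow M^1(\cO/\ell^n).
\]

Let $\rho$ be the $\ell$-adic Galois representation of $f$, with values in $\GSp_4$ and cyclotomic similitude. Beilinson's conjecture predicts that the integral motivic cohomology of $\mathrm{Ad}^*\rho\,(1)$ has rank one. The element
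\begin{equation}\label{eq:xp}
 x_p:=\rho(\Frob_p)-p\,\rho(\Frob_p)^{-1}\in\mathfrak{sp}_4
\end{equation}
is a Tate class of the adjoint motive modulo $p$. Pairing with it should give a regulator $\Reg_p$ with values in $\F_p^\times\otimes\cO$. Transcribed to this setting in the form of \cite[Conjecture 1.1]{DHRV}, Venkatesh's conjecture reads as follows.

\begin{conjecture}\label{conj}
There are an integer $a\geq1$ and a nonzero motivic class $\xi$ for $\mathrm{Ad}^*\rho\,(1)$ such that $a\cdot T_pf=\log_\ell\Reg_p(\xi)\cdot f^\vee$ for all $p$ and $\ell$ as above.
\end{conjecture}

The analogous conjecture in weight one was proved for many dihedral forms by Darmon--Harris--Rotger--Venkatesh \cite{DHRV}, in further cases up to sign by Lecouturier \cite{Lec}, and for all imaginary dihedral forms by Zhang \cite{Zha}. In those results the motive is an Artin motive and $\xi$ is a unit. For Siegel modular forms, Horawa--Prasanna \cite{HP} formulated an archimedean conjecture. For lifts from real quadratic fields they proved it for the line in motivic cohomology constructed by Ramakrishnan \cite{Ram}. Their proof goes through Petersson norms and complex $L$-values, and does not concern the operators $T_p$. We know of no earlier case of Conjecture~\ref{conj}.

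We treat the same lifts and the same classes. Let $F$ be a real quadratic field with discriminant $D$, conjugation $c$ and quadratic character $\chi$. Let $\sigma$ be a cuspidal automorphic representation of $\PGL_2(\A_F)$ of parallel weight two and arbitrary level, with $\sigma\not\cong\sigma^c$. From now on, $f$ is the paramodular newform attached to $\sigma$ by Johnson-Leung--Roberts \cite{JLR}. Its adjoint representation is the sum of the induced adjoint representation of $\sigma$ and the Asai representation. The second summand carries the motivic class and is realized in a Hilbert modular surface.

Let $\mathbb D$ be the totally definite quaternion algebra over $F$ that is split at all finite places. We realize the finite part $\sigma_f$ of $\sigma$ in the functions on $\cZ:=\mathbb D^\times\bs\PGL_2(\A_{F,f})$. We fix an equivariant isomorphism $\varphi\mapsto\eta_\varphi$ from $\sigma_f$ to the vectors of weight $(2,-2)$ in $\sigma$, which we also regard as differential forms of type $(1,1)$. A \emph{test datum} is a triple $(K,r,\varphi)$, where
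\begin{itemize}
\item $r$ is a prime;
\item $K\subset\PGL_2(\A_{F,f})$ is neat, compact and open, and $K\cap\PGL_2(\A_f)$ lies in the image of the standard subgroup $U_0(r)\subset\GL_2(\widehat\Z)$;
\item $\varphi\in\sigma_f^K$ takes values in $\cO$.
\end{itemize}
We take $N$ divisible by $6Dr$, by the level of $f$, and by the primes at which $K$ is not the standard maximal compact subgroup. Let $S$ be the Hilbert modular surface of level $K$ over $\Z[1/N]$, and let $\iota:X\to S$ be the modular curve of level $K\cap\PGL_2(\A_f)$. The function $\Delta_r(z):=\Delta(z)/\Delta(rz)$ is a unit on $X$. Ramakrishnan's class (cf.\ also \cite{Kin}) is
\[
 \Xi:=\iota_*(\Delta_r)\in\mathrm{CH}^2(S,1),
\]
and the Beilinson regulator of its $\varphi$-component is
\[
 \Reg_\infty(\Xi,\varphi):=\int_{X(\C)}\log|\Delta_r|\cdot\iota^*\eta_\varphi .
\]

If $p\nmid N$ is inert in $F$, the supersingular locus of $S_{\F_p}$ is a union of proper curves $C_z$ over $\F_p$, indexed by $z\in\cZ/K$. Each $C_z$ is a sum of two conjugate projective lines. Restricting $\Xi$ to $C_z$ and pushing forward to $\operatorname{Spec}\F_p$ gives $\langle\Xi,C_z\rangle\in\F_p^\times$. We set
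\[
 \Reg_p(\Xi,\varphi):=\sum_{z\in\cZ/K}\langle\Xi,C_z\rangle\otimes\varphi(z)\in\F_p^\times\otimes\cO .
\]
If $p$ splits in $F$, then $x_p$ has no Asai component, and we set $\Reg_p(\Xi,\varphi):=0$. Our main result is Conjecture~\ref{conj} for this class and these regulators.

\begin{theorem}\label{thm:main}
There is a test datum with $\Reg_\infty(\Xi,\varphi)\neq0$. For every such datum there are an integer $a\geq1$ and a nonzero $b\in\cO$ such that
\[
 a\cdot T_pf=b\cdot\log_\ell\Reg_p(\Xi,\varphi)\cdot f^\vee\qquad\text{in }M^1(\cO/\ell^n)
\]
for all primes $p$ and $\ell$ not dividing $N$, where $\ell^n\Vert p-1$.

Moreover, $a\cdot T_{g,s}f=0$ for every derived Hecke operator $T_{g,s}$ of degree one at $p$ (see Section~\ref{ss:derived}) whose similitude satisfies $\chi_p(\nu(g))=1$.
\end{theorem}

The theorem uses the cycle $\sum_z\varphi(z)C_z$ as the Tate class modulo $p$. We compare it with \eqref{eq:xp} when $\sigma$ comes from an elliptic curve $E$ over $F$. In that case $\rho$ is the Tate module of the Weil restriction of $E$. Let $\fg$ be its symplectic Lie algebra over $\Z_\ell$. For $\kappa\in H^1(\Z[1/N\ell],\fg^\vee(1))$, evaluation at $x_p$ gives
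\[
 x_p(\kappa)\in H^1(\F_p,\Z_\ell(1))=\F_p^\times\otimes\Z_\ell .
\]
In Section~\ref{sec:end} we attach to $(\Xi,\varphi)$ its \'etale realization $\xi_\ell\in H^1(\Z[1/N\ell],\fg^\vee(1))\otimes\Q$, which is canonical up to sign.

\begin{theorem}\label{thm:galois}
Suppose that $E$ is not isogenous over $\overline\Q$ to its conjugate. Let $(K,r,\varphi)$, $a$ and $b$ be as in Theorem~\ref{thm:main}, and fix $\ell\nmid N$.
\begin{enumerate}
\item[(i)] There are $m\geq1$ and an integral class representing $m\xi_\ell$ such that
\[
 x_p(m\xi_\ell)=\pm m\,\Reg_p(\Xi,\varphi)\qquad\text{in }\F_p^\times\otimes\Z_\ell
\]
for all $p\nmid N\ell$ that are split, or are inert with $a_p(E)\neq2p$.
\item[(ii)] Let $\kappa\in H^1(\Z[1/N\ell],\fg^\vee(1))$ and $0\neq m'\in\Z_\ell$. Let $\mathcal U\subset G_\Q$ be an open set whose intersection with $G_{\Q(\mu_{\ell^\infty})}$ meets both cosets of $G_F$. Suppose that, for every $k$, the identity
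\[
 m'\cdot T_pf=\log_\ell x_p(\kappa)\cdot f^\vee
\]
holds modulo $\ell^k$ for all $p$ that have a Frobenius element in $\mathcal U$ and are close enough to $1$ in $\Z_\ell$. Then $\kappa/m'=\pm(b/a)\,\xi_\ell$.
\end{enumerate}
\end{theorem}

\begin{remark}
We do not show that the sign in (i) is independent of $p$. Part (ii) shows that this does not affect the original form of the conjecture in \cite{Ven}. There, a Galois cohomology class is first shown, under Taylor--Wiles hypotheses, to control the derived Hecke operators, and the conjecture is that this class is a rational multiple of a motivic one.

As in \cite{HP}, we work with Ramakrishnan's classes and do not prove that they span the motivic cohomology. Nor do we prove that $\xi_\ell\neq0$. Neither statement is used.
\end{remark}

\section*{Ingredients of the main theorem}

Let $A\subset\C$ be the ring of algebraic numbers that are integral outside $N$. The proof has four ingredients.
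\begin{enumerate}
\item[\textbf{(A)}] A linear form $\cP:M^1(A)\to A$, the \emph{Fourier--Jacobi period}, which is also defined modulo $\ell^n$.
\item[\textbf{(B)}] A multiplicity one statement that recovers $T_pf$ from the period of $T_p\psi$ for a single suitable form $\psi$.
\item[\textbf{(C)}] The evaluation of this period for a theta series $\psi=f^\opt$ attached to a definite quadratic space.
\item[\textbf{(D)}] The evaluation of $\cP$ on a theta lift $\alpha^\opt\in M^1(\C)$ attached to a space of signature $(2,2)$.
\end{enumerate}

\textbf{(A)} On a modular curve, a class in $H^1$ is tested against holomorphic forms by Serre duality. On $Y$ the dual group is an $H^2$, and this method is not available. We restrict to the boundary instead. A Fourier--Jacobi coefficient of weight $2$ has theta components of weight $3/2$. Multiplying them by unary theta series in the variable $D\tau$ gives a differential on a modular curve. This operation extends to \v Cech cocycles, and $\cP$ is the resulting sum of residues. It converts derived Hecke operators on $Y$ into pairings with Shimura classes on modular curves.

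\textbf{(B)} Let $M^i_\sigma$ be the part of the coherent cohomology over $\C$, at infinite level, with the Hecke eigenvalues of $f$ at almost all primes. The representation $\Pi$ generated by $f$ occurs once in $M^0_\sigma$ and once in $M^1_\sigma$. Let $\psi\mapsto\psi^\vee$ be the equivariant map $M^0_\sigma\to\Pi\to M^1_\sigma$ that sends $f$ to $f^\vee$.

\begin{theorem}\label{thm:transfer}
Let $\psi\in M^0(A)\cap M^0_\sigma$. There is an integer $m\geq1$ such that $m\cP(\psi^\vee)\in A$ and
\[
 m\cP(\psi^\vee)\cdot T_{g,s}f=m\cP(T_{g,s}\psi)\cdot f^\vee\qquad\text{in }M^1(A/\ell^n)
\]
for all primes $p,\ell\nmid N$ and all derived Hecke operators $T_{g,s}$ at $p$.
\end{theorem}

The method of computing with a specially chosen theta series, and then passing to the newform by multiplicity one with a loss independent of $p$, is due to Zhang \cite{Zha} in weight one. We also borrow his term ``optimal''.

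\textbf{(C)} We choose a Schwartz function $\Phi^\opt$, independent of $p$, so that the unary theta series in (A) complete certain ternary theta series to theta series of maximal orders. Let $f^\opt\in M^0(A)$ be the resulting lift of $\varphi$. For inert $p$, the orders that appear are the endomorphism rings of supersingular elliptic curves. The Shimura class was evaluated on their theta series in \cite{DHRV}.

\begin{theorem}\label{thm:modp}
There is a nonzero $c_0\in\Z[1/N]$ such that
\[
 \cP(T_pf^\opt)=c_0\cdot\log_\ell\Reg_p(\Xi,\varphi)
\]
for all primes $p,\ell\nmid N$. Moreover, $\cP(T_{g,s}f^\opt)=0$ whenever $\chi_p(\nu(g))=1$.
\end{theorem}

\textbf{(D)} It remains to show that $\cP((f^\opt)^\vee)\neq0$. The same pair $(\Phi^\opt,\varphi)$ has a theta lift $\alpha^\opt\in M^1_\sigma$. By Howe duality, its $\Pi$-component is a multiple of $(f^\opt)^\vee$.

\begin{theorem}\label{thm:arch}
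There is a $c_\infty\in\C^\times$ such that $\cP(\alpha^\opt)=c_\infty\cdot\Reg_\infty(\Xi,\varphi)$.
\end{theorem}

\section*{Outline}

Part~\ref{part:one} is about the Siegel threefold. Section~\ref{sec:coh} fixes conventions, Section~\ref{sec:period} defines $\cP$, and Section~\ref{sec:analytic} expresses it as an integral. Section~\ref{sec:transfer} proves Theorem~\ref{thm:transfer}.

Part~\ref{part:two} is about theta lifts. Section~\ref{sec:theta} constructs $f^\opt$ and $\alpha^\opt$. Sections~\ref{sec:modp} and~\ref{sec:arch} compute their periods, and Section~\ref{sec:end} deduces Theorems~\ref{thm:main} and~\ref{thm:galois}.

\numberwithin{theorem}{section}
\numberwithin{equation}{section}

\part{Fourier--Jacobi periods}\label{part:one}

\section{Coherent cohomology of Siegel threefolds}\label{sec:coh}

The results of this section are known. Let $G:=\GSp_4$, with similitude $\nu$, and let $U\subset G(\widehat\Z)$ be the principal congruence subgroup of level $N$. Let $Y^+$ be the component of $Y_A$ that compactifies $\Gamma(N)\bs\cH_2$. We normalize the action of $G(\A_f)$ on cohomology so that positive rational scalars act trivially, and we write $\e(x):=e^{2\pi ix}$.

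\subsection{The cuspidal sheaf}
The modules $M^i(\Z[1/N])$ are finitely generated and do not depend on the compactification. The Hecke operators at a prime $q$ act on $M^i(R)$ when $q$ is invertible in $R$. Integrality of a form on a connected component is detected by its Fourier coefficients \cite{FC}. We use two further facts, at any neat level invertible on the base.

First, let $\pi$ be the projection to the minimal compactification. Then
\begin{equation}\label{eq:LS}
 R^i\pi_*\cL=0\qquad(i>0)
\end{equation}
by \cite{LS}. So on the preimage of an affine open set, $\cL$ has no higher cohomology and its sections commute with base change.

Second, over $\C$ the Dolbeault complex of forms that decrease rapidly along the boundary, together with their derivatives, is a fine resolution of $\cL$ \cite{Har}.

\subsection{Derived Hecke operators}\label{ss:derived}
Let $p$, $\ell$ and $n$ be as in the introduction, and let $R$ be a $\Z/\ell^n$-algebra. For $g\in G(\Q_p)$ put $U_g:=U\cap gUg^{-1}$. Let $s$ be a continuous homomorphism from the $p$-component of $U_g$ to $\Z/\ell^n$. It is trivial on unipotent elements, because these generate pro-$p$ groups. So the torsor defined by $s$ extends to an \'etale torsor on the toroidal compactification $Y_g$ of level $U_g$. This gives a class $\fS_s$ in $H^1$ of the structure sheaf of $Y_{g,R}$. Following \cite{Ven,HV}, define
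\[
 T_{g,s}:M^0(R)\to M^1(R),\qquad T_{g,s}\psi:=\Tr_{U_g}^{U}(g\psi\cup\fS_s).
\]
These operators commute with the Hecke operators at primes other than $p$ and $\ell$. The operator $T_p$ is the case $g=\mathrm{diag}(1,1,p,p)$ and $s=\log_\ell\det d$.

In the same way, let $s$ be a congruence character of level prime to $\ell$ on a subgroup of $\SL_2(\Z)$, trivial on unipotent elements. It defines a class in $H^1$ of the structure sheaf of a compact modular curve. We write $\langle\psi,s\rangle\in R$ for the Serre duality pairing of this class with a cusp form $\psi$ of weight two. For $\Gamma_0(p)$ and $s=\log_\ell d$, the class is the Shimura class $\fS_p$.

\subsection{The eigenspace of $f$}

\begin{proposition}\label{prop:spectral}
For $i=0,1$, every class in the generalized eigenspace $M^i_\sigma$ is represented by a harmonic cusp form. Moreover, $M^i_\sigma$ is the direct sum of one copy of the generic representation $\Pi$ of $G(\A_f)$ and of irreducible representations that are not generic.
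\end{proposition}

\begin{proof}
The transfer of $f$ to $\GL_4$ is the automorphic induction of $\sigma$, which is cuspidal because $\sigma\not\cong\sigma^c$. So the eigenvalues of $f$ occur in no automorphic form with proper cuspidal support. Coherent cohomology is computed by automorphic forms (\cite{Su} and Serre duality), so only cusp forms contribute to $M^i_\sigma$.

By \cite[Theorem 8.6]{Rob01} and \cite{GeT}, the cuspidal representations with these eigenvalues are the members of the global $L$-packet of $\sigma$, each with multiplicity one. Each finite local packet has exactly one generic member, and $\Pi$ is the product of these members \cite[Section 3]{JLR}. The archimedean packet consists of a holomorphic and a generic limit of discrete series. They contribute one dimension to $H^0$ and to $H^1$ respectively; see \cite[Section 2]{HP}.
\end{proof}

\section{The Fourier--Jacobi period}\label{sec:period}

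\subsection{Contraction}
Write $Z=\left(\begin{smallmatrix}\tau&z\\z&\tau'\end{smallmatrix}\right)\in\cH_2$, and embed $\SL_2$ in $\Sp_4$ so that it acts on $\tau$. Let $\cN\subset\Gamma(N)$ be the Heisenberg group generated by
\begin{equation}\label{eq:heis}
 \tau'\mapsto\tau'+N,\qquad z\mapsto z+N,\qquad (z,\tau')\mapsto(z+N\tau,\ \tau'+2Nz+N^2\tau).
\end{equation}
Let $\Gamma'\subset\SL_2(\Z)$ be the principal congruence subgroup of level $4N^2$, and put $J:=\Gamma'\ltimes\cN$.

Let $\psi=\sum c(m,\mu,m')\,\e(m\tau+\mu z+m'\tau')$ be a cusp form of weight $k$ for a congruence subgroup containing $\cN$. Put
\[
 \psi_\mu(\tau):=\sum_m c(m,\mu,1)\,\e\bigl((m-\mu^2/4)\tau\bigr),\qquad
 \vartheta_\mu(\tau):=\sum_{a\in\mu/2+\Z}\e(a^2\tau),
\]
and define the \emph{contraction} of $\psi$ by
\[
 \fc(\psi)(\tau):=\vartheta_0(D\tau)\,\psi_0(\tau)+\vartheta_1(D\tau)\,\psi_1(\tau).
\]
Let $E_4$ and $E_6$ be the Siegel Eisenstein series of level one with constant term $1$. They have integral Fourier coefficients. Their boundary values $E_4^\partial$ and $E_6^\partial$ are the elliptic Eisenstein series.

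\begin{lemma}\label{lem:contract}
The function $\fc(\psi)$ is an elliptic cusp form of weight $k$. The map $\fc$ preserves integrality, commutes with $\Gamma'$, and satisfies $\fc(E_i\psi)=E_i^\partial\,\fc(\psi)$ for $i=4,6$.
\end{lemma}

\begin{proof}
The theta decomposition \cite[Section 5]{EZ} writes the coefficient of $\e(\tau')$ in $\psi$ as
\begin{equation}\label{eq:jacobi}
 \sum_{\mu\in N^{-1}\Z/2N\Z}\psi_\mu(\tau)\sum_{a\in\mu/2+N\Z}\e(a^2\tau+2az).
\end{equation}
The $\psi_\mu$ are cusp forms of weight $k-1/2$. Under $\Gamma'$, the inner sums and the series $\vartheta_\mu(D\tau)$ all transform with the standard theta multiplier. This gives the modularity and the equivariance, and integrality is clear. For the last formula, note that $E_i=E_i^\partial+O(\e(\tau'))$ involves only integral powers of $\e(\tau')$ and that $\psi$ has no terms with $m'\leq0$.
\end{proof}

\subsection{Definition of the period}
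Let $Y_i\subset Y^+$ be the open set where $E_i\neq0$, and put $Y_{46}:=Y_4\cap Y_6$. These are preimages of affine open sets of the minimal compactification. The sections of $\cL$ on them are the quotients, of weight two, of cusp forms by powers of $E_4$, $E_6$ and $E_4E_6$. By \eqref{eq:LS}, for every $A$-algebra $R$,
\[
 H^1\bigl((Y_4\cup Y_6)_R,\cL\bigr)=\frac{\cL(Y_{46})}{\cL(Y_4)+\cL(Y_6)}\otimes_AR .
\]
Since $6$ is invertible, the affine sets $E_4^\partial\neq0$ and $E_6^\partial\neq0$ cover the compact modular curve $X(\Gamma')$. By Lemma~\ref{lem:contract}, $\fc$ extends to a map between the two \v Cech complexes.

\begin{definition}
The \emph{Fourier--Jacobi period} is the composite
\[
 \cP:M^1(R)\longrightarrow H^1\bigl((Y_4\cup Y_6)_R,\cL\bigr)\xrightarrow{\ \fc\ }H^1\bigl(X(\Gamma')_R,\Omega^1\bigr)\xrightarrow{\ \mathrm{trace}\ }R .
\]
\end{definition}

It is compatible with change of $R$. Over $\C$, it sends a cocycle $\psi\in\cL(Y_{46})$ to the sum of the residues of $2\pi i\,\fc(\psi)\,d\tau$ at the zeros of $E_4^\partial$, up to a sign convention.

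\subsection{The period of a derived Hecke operator}
Let $R:=A/\ell^n$ and let $(g,s)$ be as in Section~\ref{ss:derived}. The part of $Y_g$ over $Y^+$ is connected, with arithmetic group $\Gamma_g:=\Gamma(N)\cap U_g$. For $\delta\in\Gamma(N)$ put $J_\delta:=J\cap\delta^{-1}\Gamma_g\delta$, and let $\Gamma'_\delta$ be its image in $\Gamma'$. The character $j\mapsto s(\delta j\delta^{-1})$ of $J_\delta$ is trivial on unipotent elements. It therefore descends to a character $s_\delta$ of $\Gamma'_\delta$ with the same property. For a cusp form $\psi$ on $\ker(s|_{\Gamma_g})$, put
\[
 \fc_\delta(\psi):=\fc\Bigl(\sum_{j\in(J_\delta\cap\cN)\bs\cN}\psi|\delta j\Bigr).
\]

\begin{proposition}\label{prop:unfold}
For $\psi\in M^0(A)$,
\[
 \cP(T_{g,s}\psi)=\sum_{\delta\in\Gamma_g\bs\Gamma(N)/J}\bigl\langle\fc_\delta(g\psi),\,s_\delta\bigr\rangle .
\]
\end{proposition}

\begin{proof}
By \eqref{eq:LS}, the class $g\psi\cup\fS_s$ vanishes over $Y_i$ for $i=4,6$. So there is a section $\psi^{(i)}$ of $\cL_R$ over $Y_i$, of level $\ker(s|_{\Gamma_g})$, such that
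\[
 \psi^{(i)}|\gamma=\psi^{(i)}+s(\gamma)\,g\psi\qquad(\gamma\in\Gamma_g).
\]
The class is represented by the cocycle $\psi^{(6)}-\psi^{(4)}$.

Representatives of $\Gamma_g\bs\Gamma(N)$ are given by the products $\delta j\gamma$, with $\delta$ and $j$ as above and $\gamma\in\Gamma'_\delta\bs\Gamma'$. Hence the contraction of the trace of this cocycle is
\[
 \sum_\delta\Tr_{\Gamma'_\delta}^{\Gamma'}\bigl(\fc_\delta(\psi^{(6)})-\fc_\delta(\psi^{(4)})\bigr).
\]
The form $\fc_\delta(\psi^{(i)})$ is regular where $E_i^\partial\neq0$. Since $J_\delta$ normalizes $\cN$,
\[
 \fc_\delta(\psi^{(i)})|\gamma=\fc_\delta(\psi^{(i)})+s_\delta(\gamma)\,\fc_\delta(g\psi)\qquad(\gamma\in\Gamma'_\delta).
\]
So the difference indexed by $\delta$ represents the cup product of $\fc_\delta(g\psi)$ with the class of $s_\delta$. The trace maps on $H^1(\Omega^1)$ are compatible with finite push-forward, and the formula follows.
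\end{proof}

\section{The period over the complex numbers}\label{sec:analytic}

Write $\tau=x+iy$ and fix $t>0$. Let $\beta$ be a smooth function on $\cH_2$ with period $N$ in $z$ and in $\tau'$. For $\mu\in N^{-1}\Z$ and $a\in\R$, put $a_0:=a-\mu/2$. Let $[\beta]_\mu(\tau,a)$ be the mean value of
\[
 \beta(Z)\,\e(-\mu^2\tau/4-\mu z-\tau')
\]
over $\re z$ and $\re\tau'$, taken at $\im z=a_0y$ and $\im\tau'=t+a_0^2y$. Let $w(y,a):=2\sqrt y\,e^{-4\pi a^2y}$, so that $\int_\R w\,da=1$. For a form $\alpha=\alpha_1d\bar\tau+\alpha_2d\bar z+\alpha_3d\bar\tau'$, define
\begin{equation}\label{eq:k}
 k^t_\mu(\alpha)(\tau):=\int_\R\Bigl[(\alpha_1+a_0\alpha_2+a_0^2\alpha_3)-\frac a2(\alpha_2+2a_0\alpha_3)\Bigr]_\mu\,w\,da .
\end{equation}

\begin{proposition}\label{prop:integral}
Let $\alpha$ be a cuspidal $\bar\partial$-closed $(0,1)$-form of level $N$ with values in $\omega^2$. For all large $t$,
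\[
 \cP(\alpha)=C\int_{\Gamma'\bs\cH}\ \sum_{\mu=0,1}\vartheta_\mu(D\tau)\,k^t_\mu(\alpha)(\tau)\,dx\,dy ,
\]
where $C$ is a nonzero absolute constant.
\end{proposition}

\begin{proof}
For a smooth section $\beta$ of $\omega^2$, put
\[
 \fc^t(\beta):=\sum_{\mu=0,1}\vartheta_\mu(D\tau)\int_\R[\beta]_\mu\,w\,da .
\]
The hypersurface $\im\tau'-(\im z)^2/y=t$ is stable under the Jacobi group. On it, the coefficient of $\e(\tau')$ in $\beta$ transforms like a Jacobi form. Unfolding the Petersson product in $z$ shows that the integrals $\int[\beta]_\mu w\,da$ are the coordinates of its orthogonal projection to the theta functions in \eqref{eq:jacobi}. So $\fc^t(\beta)$ has weight two for $\Gamma'$, and it equals $\fc(\beta)$ if $\beta$ is holomorphic.

Suppose that $\bar\partial\beta=\alpha$. The chain rule gives
\[
 \partial_{\bar\tau}[\beta]_\mu=[\alpha_1+a_0\alpha_2+a_0^2\alpha_3]_\mu,\qquad
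 \partial_a[\beta]_\mu=-2iy\,[\alpha_2+2a_0\alpha_3]_\mu .
\]
Also $\partial_{\bar\tau}w=\frac{i}{4y}\,\partial_a(aw)$. Integration by parts in $a$ now gives
\begin{equation}\label{eq:dbar}
 \partial_{\bar\tau}\int_\R[\beta]_\mu\,w\,da=k^t_\mu(\alpha).
\end{equation}

Let $\psi\in\cL(Y_{46})_\C$ be a cocycle for the class of $\alpha$. There are rapidly decreasing smooth sections $\beta_i$ on $Y_i(\C)$ with $\bar\partial\beta_i=\alpha$ and $\beta_6-\beta_4=\pm\psi$. Let $\mathcal B\subset X(\Gamma')(\C)$ be a union of small discs around the zeros of $E_4^\partial$. As $t\to\infty$, the difference $E_i(Z)-E_i^\partial(\tau)$ tends to $0$ on the hypersurface, uniformly for $\tau$ in the standard fundamental domain. So for large $t$, the function $\fc^t(\beta_6)$ is defined on $\mathcal B$ and $\fc^t(\beta_4)$ is defined outside its interior. The latter decreases rapidly at the cusps.

By \eqref{eq:dbar} and Stokes' theorem, the integral in the statement is a nonzero absolute constant times
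\[
 \oint_{\partial\mathcal B}\fc^t(\beta_6-\beta_4)\,d\tau=\pm\oint_{\partial\mathcal B}\fc(\psi)\,d\tau=\pm\cP(\alpha).\qedhere
\]
\end{proof}

The next lemma uses the unfolding that underlies the zeta integrals of \cite{GRS}.

\begin{lemma}\label{lem:nongeneric}
The period $\cP$ vanishes on the non-generic summands of $(M^1_\sigma)^U$.
\end{lemma}

\begin{proof}
Let $\alpha$ be a harmonic cusp form in such a summand. A Fourier coefficient of rank one along the Siegel unipotent radical can be expanded along the unipotent subgroup of the Levi factor that fixes its index. For a cusp form the constant term of this expansion vanishes, and the other terms are Whittaker coefficients. So all Fourier coefficients of rank one of $\alpha$ and of its translates vanish.

The constant term of $k^t_\mu(\alpha)$ at $i\infty$ involves only the Fourier coefficient of $\alpha$ of index $\left(\begin{smallmatrix}\mu^2/4&\mu/2\\\mu/2&1\end{smallmatrix}\right)$, which has rank one. By \eqref{eq:dbar}, the transform of $k^t_\mu(\alpha)$ under $\gamma\in\SL_2(\Z)$ is a linear combination of the functions $k^t_{\mu'}(\alpha|\gamma)$. Hence the constant terms vanish at all cusps.

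The integral in Proposition~\ref{prop:integral} is the sum over $\mu$ of the Petersson products, in weight $1/2$, of $\vartheta_\mu(D\tau)$ with the rapidly decreasing function $y^{3/2}\overline{k^t_\mu(\alpha)}$. Now $\vartheta_0$ is a residue of an Eisenstein series, and $\vartheta_1(\tau)=\vartheta_0(\tau/4)-\vartheta_0(\tau)$. So these products vanish.
\end{proof}

\section{Proof of Theorem~\ref{thm:transfer}}\label{sec:transfer}

Choose a finite set $\Sigma$ of primes not dividing $N$ whose Hecke operators separate the eigenvalues of $f$ from the other systems in $M^0(\overline\Q)\oplus M^1(\overline\Q)$. There are three pairwise disjoint such sets, and any pair $\{p,\ell\}$ avoids one of them. So it suffices to treat $p,\ell\notin\Sigma$. Put $A':=A[1/\Sigma]$ and $R:=A'/\ell^n=A/\ell^n$. Let $\mathbb T$ be the $A'$-algebra generated by the Hecke operators at the primes in $\Sigma$ and at the primes dividing $N$.

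Let $P_0\in\mathbb T\otimes\Q$ act as the projection to $(M^0_\sigma\oplus M^1_\sigma)^U$. This is a semisimple module by Proposition~\ref{prop:spectral}. By the density theorem, there is a $P_1\in\mathbb T\otimes\Q$ that acts on $\Pi^U\subset M^0(\overline\Q)$ by
\[
 \psi'\longmapsto\cP(\psi'^\vee)\,f,
\]
and acts by zero outside the two copies of $\Pi^U$. Thus $P_1\psi=\cP(\psi^\vee)f$. By Lemma~\ref{lem:nongeneric},
\[
 P_1\alpha=\cP(P_0\alpha)\,f^\vee\qquad\text{for all }\alpha\in M^1(\overline\Q).
\]

Choose $m_1\geq1$ such that $m_1P_0,m_1P_1\in\mathbb T$ and $m_1\cP(\psi^\vee)\in A$. Choose $m_0\geq1$ that kills the torsion of $M^1(\Z[1/N])$ and $M^2(\Z[1/N])$. The map
\[
 \alpha\longmapsto(m_1P_1)\alpha-\cP\bigl((m_1P_0)\alpha\bigr)f^\vee
\]
is defined compatibly on $M^1(A')$ and $M^1(R)$, and it is killed by $m_0$ on $M^1(A')$. By the exact sequence
\[
 0\to M^1(A')/\ell^n\to M^1(R)\to M^2(A')[\ell^n]\to0,
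\]
it is killed by $m_0^2$ on $M^1(R)$. Apply it to $\alpha=T_{g,s}\psi$, and use that $T_{g,s}$ commutes with $\mathbb T$. This gives the theorem with $m=m_0^2m_1$.\qed

\part{Theta lifts}\label{part:two}

\section{Construction of the optimal classes}\label{sec:theta}

\subsection{Quadratic spaces}\label{ss:spaces}
For a quaternion algebra $B$ over $\Q$ with trace zero part $B^0$, put
\[
 V_B:=\{x\in B\otimes F:\bar x=x^c\}=\Q v\oplus\sqrt D\,B^0,\qquad v:=1 .
\]
We give it the quadratic form $Q(a+\sqrt D\,b)=a^2+D\Nrd(b)$, with bilinear form satisfying $(x,x)=2Q(x)$. Let $H_B:=\mathrm{GSO}(V_B)$, with similitude $\nu$. The group $(B\otimes F)^\times$ acts by $x\mapsto bx\bar b^c$. This identifies $H_B/\mathbb G_m$ with the restriction of scalars of $(B\otimes F)^\times/F^\times$. For $B=M_2(\Q)$ we write $V$ and $H$. The space $V$ has signature $(2,2)$.

The group $H_B$ acts on
\[
 \cQ_B:=\{(x,u)\in V_B\times\mathbb G_m:uQ(x)=1\}
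\]
by $h(x,u)=(hx,\nu(h)^{-1}u)$. The stabilizer of $(v,1)$ is $PB^\times=\SO(v^\perp)$. By Witt's theorem, two points over a field lie in the same orbit exactly when the ternary spaces $(x^\perp,uQ)$ are isometric. The Hasse--Minkowski theorem therefore gives the following.

\begin{lemma}\label{lem:hasse}
Let $(x,u)\in\cQ_B(\Q)$ with $u>0$. If $(x,u)$ lies in $H_B(\A_f)(v,1)$, then it lies in $H_B(\Q)_+(v,1)$, where $H_B(\Q)_+$ is the subgroup of positive similitude.
\end{lemma}

Let $i:B\otimes F\to B'\otimes F$ be an isomorphism of $F$-algebras, over $\Q$ or over $\A_f$. By Skolem--Noether, $i$ carries the conjugation of $B\otimes F$ to $x\mapsto wx^cw^{-1}$ for some $w$. By Hilbert's theorem 90 we may take $w\in V_{B'}$, and $w$ is then unique up to a scalar. The map
\begin{equation}\label{eq:lambda}
 \lambda:V_B\to V_{B'},\qquad\lambda(x):=i(x)w,
\end{equation}
is a similitude, and it induces $i$ on $H_B/\mathbb G_m$.

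\subsection{The two lifts}
We use the extended Weil representation of $G(\A_f)\times H(\A_f)$ on $\cS:=\cS(V(\A_f)^2\times\A_f^\times)$, as in \cite{Wal,Rob96}. The group $\Sp_4(\A_f)$ acts on $\Phi(\cdot,u)$ by the Weil representation of $(V,uQ)$, and
\[
 \bigl(\mathrm{diag}(1,1,\nu,\nu)\Phi\bigr)(x,u)=|\nu|^{-2}\Phi(x,u/\nu),\qquad
 (h\Phi)(x,u)=\Phi(h^{-1}x,\nu(h)u).
\]
For $x=(x_1,x_2)$, let $Q(x)$ be the matrix with entries $\frac12(x_i,x_j)$. We fix a Haar measure on $H(\A_f)$.

Let $B$ be definite with $B\otimes F\cong\mathbb D$, and choose an isomorphism $i:B\otimes\A_{F,f}\to M_2(\A_{F,f})$. By Skolem--Noether, $i(B\otimes F)^\times\bs\PGL_2(\A_{F,f})$ is canonically identified with $\cZ$. So $\varphi\in\sigma_f$ becomes a function on $H_B(\Q)\bs H_B(\A_f)$. We transport $\cS$ and the measure to $V_B$ by $(x,u)\mapsto(\lambda x,\nu(\lambda)^{-1}u)$. For $g\in G(\A_f)$, define
\[
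 \Theta^0(\Phi,\varphi)(Z,g):=\int_{H_B(\Q)\bs H_B(\A_f)}\varphi(h)\sum_{x\in V_B^2,\ u\in\Q_{>0}}(hg\Phi)(x,u)\,\e\bigl(u\tr Q(x)Z\bigr)\,dh .
\]
This does not depend on $(B,i)$. Indeed, a change of $i$ amounts to a left translation by an element of $H(\A_f)$. For two choices of $B$, the spaces $V_B$ are related by the rational similitude \eqref{eq:lambda}. We may therefore compute a single theta series with a different $B$ for each prime $p$.

For the second lift, write $V_\R=V^+\oplus V^-$, where $V^+$ is spanned by $v$ and $\sqrt D\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$. Accordingly $Q=Q^+-Q^-$ with $Q^\pm\geq0$. Let $\varepsilon\in V^+_\C$ be isotropic with $(v,\varepsilon)=1$. Under $\SO_2\times\SO_2\subset\GL_2(F\otimes\R)$, the function $(x,\varepsilon)^2$ has weight $\pm(2,-2)$. Of the two possible vectors $\varepsilon$, we choose the one for which this function pairs with $\eta_\varphi$. For $x\in V_\R^2$ put
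\[
 \zeta(x):=(\im Z)^{-1}\begin{pmatrix}(x_2,\varepsilon)\\-(x_1,\varepsilon)\end{pmatrix},
\]
and
\begin{equation}\label{eq:kernel}
 \Upsilon_Z(x):=\det(\im Z)\cdot\bigl({}^t\zeta(x)\,d\bar Z\,\zeta(x)\bigr)\cdot\e\bigl(\tr Q(x)Z\bigr)\,e^{-4\pi\tr(Q^-(x)\im Z)} .
\end{equation}
For diagonal $Z$, the coefficient of $d\bar\tau$ is a Gaussian in $x_1$ times a component of the Kudla--Millson form \cite{KM} in $x_2$. Lifts from $\mathrm{GO}(2,2)$ to coherent cohomology were studied in regular weight by Harris--Kudla \cite{HK}. Define
\[
 \Theta^1(\Phi,\varphi)(Z,g):=\int\eta_\varphi(h)\sum_{x\in V^2,\ u\in\Q_{>0}}(h_fg\Phi)(x,u)\,\Upsilon_Z\bigl(\sqrt u\,h_\infty^{-1}x\bigr)\,dh ,
\]
where the integral is over $H(\Q)_+\bs(\SO(V_\R)\times H(\A_f))$. Here $\gamma\in H(\Q)_+$ maps to $\gamma/\sqrt{\nu(\gamma)}$ in $\SO(V_\R)$.

\begin{proposition}\label{prop:howe}
The form $\Theta^i(\Phi,\varphi)$ defines a class in $M^i_\sigma$. There is an $\Omega\in\C$ such that, for all $\Phi$ and $\varphi$, the $\Pi$-component of $\Theta^1(\Phi,\varphi)$ equals $\Omega\cdot\Theta^0(\Phi,\varphi)^\vee$.
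\end{proposition}

\begin{proof}
The matrix with entries $(x_i,\varepsilon)(x_j,\varepsilon)$ is pluriharmonic of type $\mathrm{Sym}^2$. So the transformation law of theta series shows that $\Theta^1$ is a $(0,1)$-form with values in $\omega^2$. Both lifts are cuspidal, since the lift to $\GL_2$ vanishes when $\sigma\not\cong\sigma^c$. Both have the Hecke eigenvalues of $f$ \cite{Rob01}. The theta correspondence gives both the infinitesimal character $(1,0)$, which is that of holomorphic forms of weight two. By Kuga's lemma (see \cite{Har}), $\Theta^1$ is harmonic, and hence $\bar\partial$-closed.

The $\Pi$-components of $\Theta^0$ and $\Theta^1$ belong to
\[
 \operatorname{Hom}_{G(\A_f)\times H(\A_f)}(\cS\otimes\sigma_f,\Pi).
\]
This space has dimension at most one. Indeed, at each prime $q$ the representation of $\mathrm{GO}(V)(\Q_q)$ induced from $\sigma_q$ is multiplicity free. Howe duality for similitudes says that $\Pi_q$ corresponds to at most one irreducible representation of this group, with multiplicity one. See \cite{Rob96} and \cite[Section 1]{Rob01}. The inputs are Howe duality for isometries \cite{GT}, and the fact that no representation of $\Sp_4(\Q_q)$ occurs for both quaternary spaces of a given discriminant \cite{SZ}.

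Finally, $\sigma$ is tempered \cite{Bla}, and the global lift of a tempered cuspidal representation from $\mathrm{GO}(V_B)$ is nonzero when all its local lifts are nonzero \cite[Section 8]{Rob01}. This is how the representation generated by $f$ is constructed. So the $\Pi$-component of $\Theta^0$ is nonzero, and it spans the space above.
\end{proof}

\subsection{The optimal Schwartz function}\label{ss:opt}
Fix a test datum $(K,r,\varphi)$. For an order $\fo$ in a quaternion algebra $B$, put
\[
 \Lambda(\fo):=\{a+\sqrt D\,b\in V_B:a+b\in\fo\}.
\]
Let $\widehat\fo:=M_2(\widehat\Z)$, and let $\widehat\fo'$ be the other maximal order containing the standard Eichler order of level $r$. Define
\[
 \Psi=\textstyle\bigotimes_q\Psi_q:=\mathbf 1_{\Lambda(\widehat\fo)}-\mathbf 1_{\Lambda(\widehat\fo')}.
\]
For $q\nmid N$ the lattice $\Lambda_q:=\Lambda(M_2(\Z_q))$ is self-dual, and we let $\widetilde K_q\subset H(\Q_q)$ be its stabilizer. For $q\mid N$, choose a compact open subgroup $\widetilde K_q$ so small that $\widetilde K:=\prod_q\widetilde K_q$ maps into $K$. Then $\widetilde K\cap\PGL_2(\A_f)$ fixes $\Psi$. We normalize the measure so that $\widetilde K$ has volume $1$.

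\begin{definition}
Let $\Phi^\opt:=\bigotimes_q\Phi_q$, with the following local factors. For $q\nmid N$, let $\Phi_q$ be the characteristic function of $\Lambda_q^2\times\Z_q^\times$. For $q\mid N$, let $\Phi_q$ be an integer-valued Schwartz function such that, for $(x_2,u)\in\cQ(\Q_q)$,
\begin{equation}\label{eq:opt}
 \Phi_q(x_1,x_2,u)=\begin{cases}\Psi_q(k^{-1}x_1)&\text{if }(x_2,u)=k(v,1)\text{ with }k\in\widetilde K_q,\\0&\text{otherwise.}\end{cases}
\end{equation}
Put $f^\opt:=m_2\,\Theta^0(\Phi^\opt,\varphi)$ and $\alpha^\opt:=m_2\,\Theta^1(\Phi^\opt,\varphi)$, where the integer $m_2\geq1$ clears the denominators of the Fourier coefficients of the first series.
\end{definition}

The function $\Phi_q$ exists because \eqref{eq:opt} defines a Schwartz function on a closed subset. By Witt's theorem for self-dual lattices, \eqref{eq:opt} also holds for $q\nmid N$.

We replace $N$ by a power, so that $U$ fixes $\Phi^\opt$ and $f^\opt\in M^0(A)$. This is harmless for Theorem~\ref{thm:main}, since the kernel of pullback on $M^1$ is killed by the degree of the covering.

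\begin{lemma}\label{lem:noperiod}
There are infinitely many primes $q$ split in $F$ such that $\sigma_f$ has no nonzero $\PGL_2(\Q_q)$-invariant linear form. Consequently, $\eta_\varphi$ has integral zero over $\PGL_2(\Q)\bs\PGL_2(\A)$. Likewise, $\varphi$ has integral zero over $PB^\times(\Q)\bs PB^\times(\A_f)$ for every definite $B$ as above.
\end{lemma}

\begin{proof}
The local components of $\sigma$ are self-dual. So an invariant form at $q=\mathfrak q\mathfrak q^c$ forces $\sigma_{\mathfrak q}\cong\sigma_{\mathfrak q^c}$. If this held for almost all split $q$, strong multiplicity one would give $\sigma\cong\sigma^c$.
\end{proof}

\section{Proof of Theorem~\ref{thm:modp}}\label{sec:modp}

\subsection{The vanishing statement}
Suppose that $\chi_p(\nu(g))=1$, and let $\gamma\in\Gamma(N)$. On $Y^+$, the form $(gf^\opt)|\gamma$ is the lift $\Theta^0$ of a Schwartz function that agrees with $\Phi^\opt$ away from $p$. Its $p$-component is supported on $u\in\nu(g)\Z_p^\times$, and these $u$ are similitude factors of $H(\Q_p)$.

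A contribution to the coefficient of $\e(\tau')$ comes from a point $(x_2,u)\in\cQ_B(\Q)$ with $u>0$. The ternary space $(x_2^\perp,uQ)$ is isotropic at every $q\neq p$ by \eqref{eq:opt}. It is isotropic at $p$ by the preceding remark and Witt's theorem. It is also positive definite, which contradicts Hilbert reciprocity. So every $\fc_\delta(gf^\opt)$ vanishes, and Proposition~\ref{prop:unfold} gives $\cP(T_{g,s}f^\opt)=0$.

This includes the first assertion of the theorem for split $p$. For the rest of the section, $p$ is inert in $F$ and $B$ is the definite quaternion algebra of discriminant $p$. Then $B\otimes F\cong\mathbb D$.

\subsection{Supersingular curves}\label{ss:ss}
We use the description of the supersingular locus in \cite{KR} and \cite[Section 1]{TX}. The divisor of one partial Hasse invariant on $S_{\F_{p^2}}$ is a disjoint union of projective lines $C_z^+$, indexed Hecke-equivariantly by $z\in\cZ/K$. We have $C_z=C_z^++C_z^-$, where $C_z^-$ is the conjugate of $C_z^+$. These lines and the supersingular points of $X$ are defined over $\F_{p^2}$, because the square of Frobenius permutes them through a central element.

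Let $\fo_p$ be the maximal order of $B_p$. A choice of supersingular elliptic curve identifies $B\otimes\A_f^p$ with $M_2(\A_f^p)$. The uniformization extends this to an isomorphism $i$ as in Section~\ref{sec:theta} with $i(\fo_p)\subset M_2(\cO_{F,p})$, and it gives
\[
 X^{\mathrm{ss}}=PB^\times(\Q)\bs PB^\times(\A_f)/(K\cap\PGL_2(\A_f^p))\,\fo_p^\times .
\]
If $x\in X^{\mathrm{ss}}$ is represented by $h$, then $\iota(x)$ lies on $C^+_{i(h)}$, and we put $\varphi(x):=\varphi(i(h))$. The point $x$ gives an isogeny $E_x\to E'_x$ of degree $r$. Replacing the $p$-components of $\widehat\fo$ and $\widehat\fo'$ by $\fo_p$, we have
\[
 \End E_x=B\cap h\widehat\fo h^{-1},\qquad\End E'_x=B\cap h\widehat\fo'h^{-1}.
\]

The partial Hasse invariant restricts to the Hasse invariant of $X$, whose zeros are simple. So $\sum_z\iota^*C_z^+$ is the reduced divisor $X^{\mathrm{ss}}$. Writing $\Nm$ for the norm from $\F_{p^2}$ to $\F_p$, the projection formula gives
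\begin{equation}\label{eq:reg}
 \Reg_p(\Xi,\varphi)=\sum_{x\in X^{\mathrm{ss}}}\Nm\Delta_r(x)\otimes\varphi(x).
\end{equation}

For a supersingular elliptic curve $E$, put $\theta_E(\tau):=\sum_{b\in\End E}\e(\deg(b)\,\tau)$.

\begin{proposition}[Darmon--Harris--Rotger--Venkatesh]\label{prop:dhrv}
There is a $c(p,r)\in\Z/\ell^n$ such that, for all $x\in X^{\mathrm{ss}}$,
\[
 \langle\theta_{E_x}-\theta_{E'_x},\,\fS_p\rangle=\pm\tfrac16\log_\ell\Nm\Delta_r(x)+c(p,r).
\]
The sign depends only on conventions.
\end{proposition}

\begin{proof}
Extend $\log_\ell$ to $\F_{p^2}^\times$, and let $\mathcal E_{p+1}$ be the elliptic Eisenstein series of weight $p+1$. The higher Eisenstein element of \cite[Definition 4.6]{DHRV} is, up to sign, the function
\[
 \Sigma_1(E)=\tfrac1{12}\log_\ell\bigl(\mathcal E_{p+1}^{12}/\Delta^{p+1}\bigr)(E)
\]
on supersingular elliptic curves. Let $\Sigma_0$ be the constant function $1$. By \cite[Theorem 5.4]{DHRV}, the adjoint of the theta correspondence sends $\fS_p$ to
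\[
 \tfrac12(\Sigma_1\otimes\Sigma_0+\Sigma_0\otimes\Sigma_1)\pmod{\Sigma_0\otimes\Sigma_0}.
\]
In their normalization the lift of $E\otimes E$ is $\frac12\theta_E$. So the pairing in the statement is $2(\Sigma_1(E_x)-\Sigma_1(E'_x))$.

Match the invariant differentials of $E_x$ and $E'_x$ by the isogeny. By Robert \cite{Rt}, the ratio of the two values of $\mathcal E_{p+1}$ depends only on the degree $r$. The ratio of the two values of $\Delta^{p+1}$ is $\Nm\Delta_r(x)$, up to a fixed power of $r$.
\end{proof}

\subsection{The local calculation at $p$}
Write $B_p=\Q_{p^2}\oplus\Q_{p^2}\varpi$, with $\varpi^2=p$. Since $D$ is a non-square unit, we find
\[
 \Lambda(\fo_p)=(\Z_pv_+\oplus\Z_pv_-)\perp\Lambda_0,\qquad v=v_++v_- .
\]
Here $Q(a_+v_++a_-v_-)=a_+a_-$, and $\Lambda_0$ is $\Z_{p^2}$ with the form $-Dp\,\Nm$. The lattices
\[
 \Lambda^\pm:=\Z_pv_\pm\oplus p\Z_pv_\mp\oplus\Lambda_0
\]
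are self-dual for $p^{-1}Q$ and stable under $\fo_p^\times$. They correspond to the two vertices of the tree of $\PGL_2(F_p)$ that are fixed by $\fo_p^\times$. After relabeling, we may assume that $\lambda$ is the identity away from $p$ and carries $\Lambda^+$ to $\Lambda_p$. On $V_B$, the $p$-component of $\Phi^\opt$ is then the characteristic function of $(\Lambda^+)^2\times p^{-1}\Z_p^\times$.

Let $g=\mathrm{diag}(1,1,p,p)$. We write $\doteq$ for equality up to an integral power of $p$, which is $1$ modulo $\ell^n$. Then
\begin{equation}\label{eq:gphi}
 g\Phi_p\doteq\mathbf 1_{\Lambda^+}(x_1)\,\mathbf 1_{\Lambda^+}(x_2)\,\mathbf 1_{\Z_p^\times}(u).
\end{equation}

The cosets $\Gamma_g\bs\Gamma(N)$ correspond to the Lagrangian planes in $\F_p^4$. The group $J$ fixes a line and has two orbits, according to whether the plane contains this line. They are represented by $1$ and by an element $\delta\in\Gamma(N)$ that is congruent modulo $p$ to the Weyl element of the $\SL_2$ acting on $\tau'$. The first orbit contributes nothing to Proposition~\ref{prop:unfold}, because $uQ(x_2)\in p\Z_p$ on the support of \eqref{eq:gphi}. For the second,
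\[
 \Gamma'_\delta=\Gamma'\cap\Gamma_0(p),\qquad s_\delta=\log_\ell d .
\]

The element $\delta$ acts on \eqref{eq:gphi} by the Fourier transform in $x_2$, multiplied by the Weil index of $V_{B,p}$, which is $-1$. This replaces $\mathbf 1_{\Lambda^+}(x_2)$ by $-p^{-2}\mathbf 1_{p^{-1}\Lambda^+}(x_2)$.

The $p^2$ cosets of $J_\delta\cap\cN$ in $\cN$ are represented by products of powers of the first and third generators in \eqref{eq:heis}. The first generator acts trivially on the coefficient of $\e(\tau')$. The third acts by $x_1\mapsto x_1\pm Nx_2$. So for $(x_2,u)\in\cQ_B(\Q_p)$, the Schwartz function that computes $\fc_\delta(gf^\opt)$ has $p$-component
\[
 \Phi'_p(x_1,x_2,u)\doteq-\mathbf 1_{\Lambda^++\Z_px_2}(x_1)\,\mathbf 1_{p^{-1}\Lambda^+}(x_2)\,\mathbf 1_{\Z_p^\times}(u).
\]
On its support, $px_2$ is a primitive vector of $\Lambda^+$. By Witt's theorem for self-dual lattices, the pairs $(x_2,u)$ that occur form a single orbit under $\widetilde K_p$, namely that of $(v,1)$. Moreover,
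\[
 \Lambda^++\Z_pv=\Lambda(\fo_p).
\]
Thus, up to a power of $p$, the function $-\Phi'_p$ satisfies \eqref{eq:opt} with $\Psi_p=\mathbf 1_{\Lambda(\fo_p)}$.

\subsection{The global calculation}
By Lemma~\ref{lem:hasse}, only the rational orbit of $(v,1)$ contributes to the coefficient of $\e(\tau')$. Unfolding the integral that defines $\Theta^0$ and using \eqref{eq:opt}, we find that this coefficient is, up to a power of $p$,
\[
 -m_2\,m_3\sum_{x\in X^{\mathrm{ss}}}\varphi(x)\Bigl(\sum_{x_1\in\Lambda(\End E_x)}-\sum_{x_1\in\Lambda(\End E'_x)}\Bigr)\e\bigl(Q(x_1)\tau+(x_1,v)z\bigr).
\]
Here $m_3$ is the index of $\widetilde K\cap\PGL_2(\A_f)$ in $K\cap\PGL_2(\A_f)$, which does not depend on $p$. There are no stabilizers, since $K$ is neat.

For an order $\fo\subset B$, the component of index $\mu$ of the series attached to $\Lambda(\fo)$ is the sum of $\e(D\Nrd(b)\tau)$ over the $b\in B^0$ with $\mu/2+b\in\fo$. We have
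\begin{equation}\label{eq:glue}
 \fo=\bigsqcup_{\mu=0,1}\ (\mu/2+\Z)\times\{b\in B^0:\mu/2+b\in\fo\}.
\end{equation}
So the contraction of this series is $\sum_{b\in\fo}\e(D\Nrd(b)\tau)$. Therefore
\[
 \fc_\delta(gf^\opt)(\tau)\doteq-m_2\,m_3\sum_{x\in X^{\mathrm{ss}}}\varphi(x)\,(\theta_{E_x}-\theta_{E'_x})(D\tau).
\]

The map $\tau\mapsto D\tau$ from $X(\Gamma'\cap\Gamma_0(p))$ to $X_0(p)$ has degree $m_4:=[\SL_2(\Z):\pm\Gamma']$, and it pulls $\fS_p$ back to the class of $s_\delta$. Proposition~\ref{prop:unfold} now gives
\[
 \cP(T_pf^\opt)=-\frac{m_2m_3m_4}{D}\sum_{x\in X^{\mathrm{ss}}}\varphi(x)\,\langle\theta_{E_x}-\theta_{E'_x},\,\fS_p\rangle .
\]
We apply Proposition~\ref{prop:dhrv}. The constant $c(p,r)$ drops out, because $\sum_x\varphi(x)=0$ by Lemma~\ref{lem:noperiod}. By \eqref{eq:reg}, the theorem holds with $c_0=\pm m_2m_3m_4/(6D)$.\qed

\section{Proof of Theorem~\ref{thm:arch}}\label{sec:arch}

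We insert $\alpha^\opt$ into Proposition~\ref{prop:integral} and let $t$ tend to infinity. Throughout the section, $\sim$ denotes equality up to a nonzero constant independent of $t$.

\subsection{A single term}
Take $x_2=v$ and $x_1=\frac\mu2v+b$, with $b\in v^\perp$. At the points $Z$ used in \eqref{eq:k}, we have $\det\im Z=yt$ and
\[
 (1,a_0)\,\zeta(x)=\frac{(v,\varepsilon)}y,\qquad(0,1)\,\zeta(x)=-\frac{(b+av,\varepsilon)}t,
\]
and also $\tr(Q^-(x)\im Z)=yQ^-(b+av)+tQ^-(v)$. For $h\in\SO(V_\R)$, the same formulas hold for $\Upsilon_Z(h^{-1}x)$, with $\varepsilon$ and $Q^-$ replaced by $h\varepsilon$ and $Q_h^-:=Q^-\circ h^{-1}$. Substituting \eqref{eq:kernel} into \eqref{eq:k}, we find that $\Upsilon_Z(h^{-1}x)$ contributes
\begin{equation}\label{eq:term}
 \frac2y\,e^{-4\pi tQ_h^-(v)}\,\e\bigl(Q(b)\re\tau\bigr)\Bigl(t\,(v,h\varepsilon)^2\phi_{0,h}(\sqrt y\,b)+(v,h\varepsilon)\,\phi_{1,h}(\sqrt y\,b)\Bigr)
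\end{equation}
to $k^t_\mu$. Here, with the Gaussian $\phi_h:=e^{-2\pi(Q+2Q_h^-)}$ on $V_\R$,
\begin{align*}
 \phi_{0,h}(b)&:=\int_\R\phi_h(b+av)\,e^{-2\pi a^2}\,da,\\
 \phi_{1,h}(b)&:=\int_\R(b+av,h\varepsilon)\,\phi_h(b+av)\,a\,e^{-2\pi a^2}\,da .
\end{align*}

In the Weil representation of $\SL_2(\R)$, the functions $\phi_h$ and $(\cdot,h\varepsilon)\phi_h$ have weights $0$ and $1$. The functions $e^{-2\pi a^2}$ and $ae^{-2\pi a^2}$ on $\R v$ have weights $1/2$ and $3/2$. So $\phi_{0,h}$ and $\phi_{1,h}$ are Schwartz functions on $v^\perp$ of weight $-1/2$. They do not depend on $t$, and their Schwartz seminorms grow at most polynomially in $h$.

\subsection{Unfolding}
By Lemma~\ref{lem:hasse} and \eqref{eq:opt}, the coefficient of $\e(\tau')$ in $\alpha^\opt$ unfolds to an integral over $h\in\PGL_2(\R)\bs\SO(V_\R)$ and $h'\in\PGL_2(\Q)\bs\PGL_2(\A)$. Up to a constant, the integrand is
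\[
 \eta_\varphi(h'h)\sum_{x_1\in V}\Psi(h_f'^{-1}x_1)\,\Upsilon_Z\bigl((h'_\infty h)^{-1}(x_1,v)\bigr).
\]
Sum \eqref{eq:term} over $b$, multiply by $\vartheta_\mu(D\tau)$, and sum over $\mu$. By \eqref{eq:glue}, the result is
\[
 2y^{-2}e^{-4\pi tQ_h^-(v)}\Bigl(t\,(v,h\varepsilon)^2\,\theta_0(\tau;h',h)+(v,h\varepsilon)\,\theta_1(\tau;h',h)\Bigr).
\]
Here $\theta_j$ is the value at $(\tau,h')$ of a theta kernel of weight zero for the quadratic space $(M_2(\Q),D\det)$. Its finite Schwartz function is $\mathbf 1_{\widehat\fo}-\mathbf 1_{\widehat\fo'}$, and its archimedean one is the product of $\phi_{j,h}$ with a Gaussian on the scalars.

The two orders are conjugate under $\PGL_2(\A_f)$. So all $\SL_2(\A_f)$-translates of $\mathbf 1_{\widehat\fo}-\mathbf 1_{\widehat\fo'}$ vanish at $0$. Hence $\theta_j$ decreases rapidly at every cusp in $\tau$, with bounds polynomial in $h$ and $h'$. The cusp form $\eta_\varphi(h'h)$ decreases rapidly in $h'$, with bounds polynomial in $h$. It follows that
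\[
 I_j(h):=(v,h\varepsilon)^{2-j}\int_{\PGL_2(\Q)\bs\PGL_2(\A)}\eta_\varphi(h'h)\int_{\Gamma'\bs\cH}\theta_j(\tau;h',h)\,\frac{dx\,dy}{y^2}\,dh'
\]
is continuous and of polynomial growth, and that we may interchange the integrals. Proposition~\ref{prop:integral} becomes
\[
 \cP(\alpha^\opt)\sim\int_{\PGL_2(\R)\bs\SO(V_\R)}e^{-4\pi tQ_h^-(v)}\bigl(t\,I_0(h)+I_1(h)\bigr)\,dh
\]
for all large $t$.

\subsection{The limit}
The map $h\mapsto h^{-1}v$ identifies the domain of integration with the quadric $Q^+-Q^-=1$. Use the coordinate $\varrho:=Q^-\in[0,\infty)$ and the two angles in $V^+$ and $V^-$. The invariant measure is $d\varrho$ times the angular measure. The locus $\varrho=0$ is the orbit of $v$ under $\SO(V^+)$. By the choice of $\varepsilon$, the function $I_0$ is constant on it. Letting $t\to\infty$, we obtain
\[
 \cP(\alpha^\opt)\sim I_0(1).
\]

For $h=1$ the function $\phi_{0,h}$ is half the standard Gaussian of $v^\perp$. Let $z\in Y_0(r)(\C)$ be the image of $h'$. Let $\Theta(\tau;z_1,z_2)$ be Siegel's theta function of the unimodular lattice $(M_2(\Z),\det)$. Then
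\[
 \theta_0(\tau;h',1)\sim\Theta(D\tau;z,z)-\Theta(D\tau;rz,rz).
\]
The regularized theta lift of the constant function \cite[Theorem 13.3]{Bor} is
\[
 \int^{\mathrm{reg}}_{\SL_2(\Z)\bs\cH}\Theta(\tau;z_1,z_2)\,\frac{dx\,dy}{y^2}=-\tfrac16\log\bigl(\|\Delta\|(z_1)\,\|\Delta\|(z_2)\bigr)+\text{constant},
\]
where $\|\Delta\|(z):=|\Delta(z)|(\im z)^6$. So the integral of $\theta_0(\tau;h',1)$ over $\Gamma'\bs\cH$ is a nonzero multiple of $\log|\Delta_r(z)|$, plus a constant. The constant contributes nothing, by Lemma~\ref{lem:noperiod}. Hence $I_0(1)\sim\Reg_\infty(\Xi,\varphi)$.\qed

\section{Proofs of Theorems~\ref{thm:main} and~\ref{thm:galois}}\label{sec:end}

\subsection{Existence of a test datum}
The nonvanishing of the regulator goes back to Ramakrishnan \cite{Ram}. We recall the argument, since we need it for the particular units $\Delta_r$. Put
\[
 \mathcal R(\varphi):=\int_{\PGL_2(\Q)\bs\PGL_2(\A)}\eta_\varphi\cdot\log\|\Delta\| .
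\]

Consider the integral of $\eta_\varphi$ against an Eisenstein series of weight zero on $\PGL_2(\A)$, normalized so that its pole is at $s=1$. The residue of the Eisenstein series is constant, so the integral is holomorphic at $s=1$ by Lemma~\ref{lem:noperiod}. Its value there is a $\PGL_2(\A_f)$-invariant pairing of $\sigma_f$ with the induced representation.

By \cite{Fli}, the integral is a partial Asai $L$-function times local integrals. These can be made nonzero at $s=1$ at the finite places, and the archimedean one is a Gamma function. The $L$-function does not vanish at $s=1$ \cite{Sha}. So the pairing is nonzero. The induced representation at $s=1$ is generated by its spherical vector. Kronecker's limit formula therefore shows that $\mathcal R\neq0$.

Let $r$ be one of the primes in Lemma~\ref{lem:noperiod}. Up to an additive constant, $\log|\Delta_r|$ is the difference of $\log\|\Delta\|$ and its translate by $\mathrm{diag}(r,1)^{\pm1}\in\PGL_2(\Q_r)$. Suppose that $\Reg_\infty(\Xi,\varphi)=0$ for all $K$ and $\varphi$. Then $\mathcal R$ is invariant under this element and under $\PGL_2(\Z_r)$, hence under $\PGL_2(\Q_r)$. This is a contradiction.

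\subsection{Proof of Theorem~\ref{thm:main}}
Fix a test datum with $\Reg_\infty(\Xi,\varphi)\neq0$. By Theorem~\ref{thm:arch}, Lemma~\ref{lem:nongeneric} and Proposition~\ref{prop:howe},
\[
 0\neq\cP(\alpha^\opt)=\Omega\cdot\cP\bigl((f^\opt)^\vee\bigr).
\]
Apply Theorem~\ref{thm:transfer} to $\psi=f^\opt$, and put $a':=m\,\cP((f^\opt)^\vee)$ and $b':=mc_0$. These are nonzero elements of $A$ that do not depend on $p$ or $\ell$. Theorem~\ref{thm:modp} gives
\[
 a'\cdot T_pf=b'\cdot\log_\ell\Reg_p(\Xi,\varphi)\cdot f^\vee\qquad\text{in }M^1(A/\ell^n).
\]
It also gives $a'\cdot T_{g,s}f=0$ when $\chi_p(\nu(g))=1$.

After multiplication by a power of $N$, the elements $a'$ and $b'$ lie in the ring of integers $\cO'\supset\cO$ of a number field. By faithful flatness the identities hold in $M^1(\cO/\ell^n)\otimes_\cO\cO'$. Apply an $\cO$-linear map $\cO'\to\cO$ that kills neither $a'$ nor $b'$. Then multiply by an element of $\cO$ that turns the image of $a'$ into a positive integer. This gives $a$ and $b$.\qed

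\subsection{Proof of Theorem~\ref{thm:galois}}
The restriction of $\rho$ to $G_F$ is the sum of the Tate modules of $E$ and $E^c$. Write $\fg\otimes\Q=\fg_0\oplus W$, where $\fg_0=\mathfrak{sl}_2\oplus\mathfrak{sl}_2$ is the block diagonal part and $W$ is the off-diagonal part. By the theorems of Serre and Faltings, the image of $G_{F(\mu_{\ell^\infty})}$ is open in $\SL_2(\Z_\ell)^2$, and the image of $G_F$ contains a scalar of infinite order. In particular, $W$ is absolutely irreducible under every open subgroup of $G_{F(\mu_{\ell^\infty})}$.

The representation $W$ is the Asai representation, twisted to have weight zero. By \cite{BL},
\[
 H^2_c(S_{\overline\Q},\Q_\ell(1))[\sigma]\cong\sigma_f^K\otimes W,
\]
and $\sigma$ occurs in no other degree. Let $\iota_\varphi:W\to\varphi\otimes W$ be a Galois-equivariant isomorphism, normalized in terms of the intersection form by
\begin{equation}\label{eq:norm}
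 \iota_\varphi(x)\cdot\iota_\varphi(x)=\tfrac12\|\varphi\|^2\tr(x^2),\qquad\|\varphi\|^2:=\sum_{z\in\cZ/K}\varphi(z)^2 .
\end{equation}
It exists over $\overline\Q_\ell$ and is unique up to sign. Equation \eqref{eq:sign} below shows that it is defined over $\Q_\ell$. The $\sigma$-component of the \'etale class of $\Xi$ is a Galois cohomology class with values in $H^2(S_{\overline\Q},\Q_\ell(2))[\sigma]$. We define $\xi_\ell$ as its image in $W^\vee(1)$ under the dual of $\iota_\varphi$.

\emph{Proof of (i).} For split $p$ we have $x_p\in\fg_0$, and both sides vanish. Let $p$ be inert, and let $\alpha$ and $\beta$ be the eigenvalues of Frobenius on $E$ over $\F_{p^2}$. Then $\Frob_p$ acts on $W$ with eigenvalues $\alpha/p$, $\beta/p$, $1$ and $-1$. Moreover, $x_p\in W$ and
\[
 \tr(x_p^2)=4\,(a_p(E)-2p).
\]
So if $a_p(E)\neq2p$, the fixed space of $\Frob_p$ in $W$ is the line spanned by $x_p$.

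The class of $C(\varphi):=\sum_z\varphi(z)C_z$ is fixed by Frobenius, and it lies in $\varphi\otimes W$ by Hecke equivariance. On the $\sigma$-component, the intersection matrix of the two families $C^+$ and $C^-$ is
\[
 \begin{pmatrix}-2p&a_p(E)\\a_p(E)&-2p\end{pmatrix}
\]
by \cite[Section 1]{TX}. Hence $C(\varphi)^2=2(a_p(E)-2p)\|\varphi\|^2$. Comparing with \eqref{eq:norm}, we get
\begin{equation}\label{eq:sign}
 [C(\varphi)]=\pm\,\iota_\varphi(x_p).
\end{equation}
\'Etale cycle classes are compatible with restriction to $C_z$ and with push-forward to $\operatorname{Spec}\F_p$. This gives (i). The integer $m$ clears the denominators of $\iota_\varphi$ and of the projection to the $\sigma$-component, and kills the torsion in the integral cohomology.

\emph{Proof of (ii).} Put $\mathcal G:=G_{\Q(\mu_{\ell^\infty})}$, and for $\gamma\in\mathcal G$ put $x(\gamma):=\rho(\gamma)-\rho(\gamma)^{-1}$. Choose cocycles for $\kappa$ and $\xi_\ell$. Let $\gamma\in\mathcal U\cap\mathcal G$ satisfy $\tr\rho(\gamma^2)\neq4$, which is an open and dense condition. Approximate $\gamma$ by Frobenius elements, and compare the hypothesis with Theorem~\ref{thm:main} and with (i). Since $f^\vee$ is not torsion, we obtain in the limit
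\[
 a\,\langle\kappa(\gamma),x(\gamma)\rangle=\pm\,m'b\,\langle\xi_\ell(\gamma),x(\gamma)\rangle .
\]
The right side is zero for $\gamma\in G_F$. On the other coset, each sign holds on a closed subset, so one sign holds on a nonempty open subset. Let $\kappa':=a\kappa\mp m'b\,\xi_\ell$ for this sign. There are then an open normal subgroup $\mathcal G'$ of $\mathcal G$ contained in $G_F$, and elements $\gamma_0\in G_F$ and $\gamma_1\notin G_F$ of $\mathcal G$, such that
\[
 \langle\kappa'(\gamma),x(\gamma)\rangle=0\qquad\text{for }\gamma\in\gamma_0\mathcal G'\cup\gamma_1\mathcal G' .
\]

Replacing $\gamma$ by $\gamma'\gamma$ with $\gamma'\in\mathcal G'\cap\ker\rho$ gives $\langle\kappa'(\gamma'),x(\gamma)\rangle=0$. The image of $\mathcal G'$ is open in $\SL_2(\Z_\ell)^2$, so these elements $x(\gamma)$ span $\fg_0\oplus W$. Hence $\kappa'$ vanishes on a subgroup of finite index in $\ker\rho$, and therefore on $\ker\rho$. It is thus inflated from the image of $\rho$. This image has a central element that acts on $\fg^\vee(1)$ by a scalar different from $1$, so its cohomology with rational coefficients in $\fg^\vee(1)$ vanishes. We conclude that $\kappa'=0$.\qed

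\end{document}
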